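\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{probs}[thm]{Problems}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vp}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title{Approximate transitivity and spectral multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A30, 37A05, 46L36}

\begin{abstract}
We prove that approximate transitivity, in the sense of Connes and
Woods, does not imply simple spectrum. We construct a weakly mixing,
probability preserving transformation of infinite spectral multiplicity
which is approximately transitive in $L_p$ for every $1\le p<2$. Hence
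the theorem of Hawkins and Robinson, that approximate transitivity in
$L_2$ implies simple spectrum, fails for every smaller exponent. It also
follows that an approximately transitive transformation need not have
funny rank one, and that the flow of weights of an ITPFI factor can
preserve a probability measure and have infinite spectral multiplicity.
\end{abstract}

\maketitle

\section{Introduction}

If $T$ is an invertible measure preserving transformation of a standard
probability space $(X,\mu)$, its {\em Koopman operator} is defined by
$Uf=f\circ T^{-1}$, so that $U\one_E=\one_{TE}$. We refer to the
functions $U^sf$, $s\in\Z$, as the translates of $f$. Given
$1\le p<\infty$, we say that $T$ is AT$(p)$ if for all nonnegative
$f_1,\dots,f_r\in L_p(\mu)$ and all $\vp>0$ there are a nonnegative
$f\in L_p(\mu)$ and finitely supported sequences $(a_{i,s})_{s\in\Z}$ of
nonnegative numbers such that
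$$\Big\|f_i-\sum_{s\in\Z}a_{i,s}U^sf\Big\|_p<\vp
\qquad\text{for }i=1,\dots,r.$$
The transformation is {\em approximately transitive}, or AT, if it is
AT$(1)$. Connes and Woods \cite{CW} introduced this property, for
nonsingular group actions, and proved that it characterizes the flows of
weights of infinite tensor products of type I factors (ITPFI factors).
They also showed that a probability preserving AT transformation is
ergodic and has zero entropy.

Two other properties express that translates of one function approximate
everything, and one would like to know how AT compares with them. The
{\em spectral multiplicity} of $T$ is the least number of functions whose
translates span a dense subspace of $L_2(\mu)$, and $T$ has {\em simple
spectrum} if this number is one. The transformation has {\em funny rank
one} if for all measurable sets $E_1,\dots,E_r$ and all $\vp>0$ there are
a set $Y$ and a finite $\Lambda\subset\Z$ such that the sets $T^\lambda Y$,
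$\lambda\in\Lambda$, are pairwise disjoint and each $E_i$ differs from a
union of some of them by a set of measure less than $\vp$. This notion is
due to Thouvenot, see \cite{F}. It clearly implies AT$(p)$ for all $p$.
Hawkins and Robinson \cite{HR} proved that AT$(2)$ implies simple spectrum.

This leaves the problem of whether AT itself implies simple spectrum, and
the related problem of whether it implies funny rank one. We refer to
\cite{HR}, \cite{DQ}, \cite{AL1} and \cite{AL2} for background. Dooley and
Quas \cite{DQ} gave a necessary condition for AT and used it to exhibit
zero entropy transformations which are not AT. El Abdalaoui and
Lema\'nczyk \cite{AL1} developed a spectral criterion for the failure of
AT, which applies to certain systems with a Lebesgue component, such as the
Rudin--Shapiro system. In the converse direction, they found actions of
torsion abelian groups which have simple spectrum and are not AT
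\cite{AL2}. As far as we know, no probability preserving AT transformation
was known to have multiplicity even two, or to fail to have funny rank one.

We show that both problems have a negative answer. In Section~\ref{S3} we
construct a weakly mixing transformation which is AT$(p)$ for every
$1\le p<2$ and has infinite spectral multiplicity. Moreover, indicator
functions are approximated by sums of translates of a single indicator
function, with all coefficients equal to one. Thus the example falls short
of funny rank one only because these translates overlap slightly.

A count in the construction parallels one in the proof by Freeman, Odell,
Schlumprecht and Zs\'ak that $L_p(\mathbb R^d)$ has an unconditional
Schauder frame of translates when $p>2$ \cite[Theorem~3.2]{FOSZ}. Their
generator contains many copies, say $q$, of a given basis vector, at
positions whose differences are far apart. A sum of $q$ suitable translates
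of these copies consists of $q$ diagonal terms, which lie on top of each
other, and about $q^2$ off-diagonal terms, which are disjointly supported.
The two groups contribute $q^p$ and about $q^2$ to the $p$th power of the
norm. For $p>2$ the diagonal reproduces the basis vector and the rest is an
error. We use the same count for $p<2$, where the roles are exchanged. Our
off-diagonal terms tile the sets which we want to approximate, and the
diagonal is an error of order $q^{p-2}$. This error is not small in $L_2$,
which leaves room for spectral multiplicity.

The finite version of this construction occupies Section~\ref{S2}. Several
of its ingredients are borrowed. In place of distinct differences we
use unique factorization of polynomials over a finite field, as Bose and
Chowla \cite{BC} did to construct Sidon sets. The terms are indexed by
pairs $(A,r)$ of a set and a point, and are grouped according to
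$A\cup\{r\}$. This is the pattern of the caching scheme of Maddah-Ali and
Niesen \cite{MN}, and it decomposes a nearly complete bipartite graph into
induced matchings, compare \cite{AMS}. In Section~\ref{S3} we compute
correlations by means of matrix Riesz products, as is done for
substitutions \cite{Q}, and we obtain weak mixing from Chacon's spacer
\cite{C}. Section~\ref{S4} lists some questions which remain.

\section{Almost tilings by translates}\label{S2}

For $N\in\N$ we write $[N]=\{0,1,\dots,N-1\}$. A finite set $\Omega$ is
given the uniform probability measure, and $L_2^0(\Omega)$ denotes the
Hilbert space of complex functions on $\Omega$ with mean zero. A map
$w:\Omega'\to\Omega$ between finite sets is {\em balanced} if all its
fibres have the same size. In that case $V_wg=g\circ w$ defines an isometry
$V_w:L_2^0(\Omega)\to L_2^0(\Omega')$. We call an operator $M$ between
Hilbert spaces {\em conformal} if $M^*M$ is a scalar multiple of the
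identity, possibly zero. Products and scalar multiples of conformal
operators are conformal.

A sequence $(w_j)_{j\in[N]}$ of maps from $\Omega'$ to $\Omega$ assigns to
each $\omega\in\Omega'$ a word $w_0(\omega)\cdots w_{N-1}(\omega)$ in the
alphabet $\Omega$. Part i) of the next theorem says that the positions of
the letter $a$ in this word are almost tiled by translates of a set
$B_\omega$. The tile does not depend on $a$, and the translations do not
depend on $\omega$. Part ii) will be responsible for the multiplicity.

\begin{thm}\label{T:1}
Let $1\le p<2$ and $\vp>0$, and let $\Omega$ be a set whose cardinality
$k\ge2$ is a power of $2$. Then there exist a set $\Omega'$ whose
cardinality is a power of $2$ larger than $k$, a number $N\in\N$, balanced
maps $w_j:\Omega'\to\Omega$ for $j\in[N]$, sets $B_\omega\subset[N]$ for
$\omega\in\Omega'$, and pairwise disjoint sets $\Lambda_a\subset[N]$ for
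$a\in\Omega$, such that $\Lambda_a+B_\omega\subset[N]$ for all $a$ and
$\omega$, and the following hold.
\begin{itemize}
\item[i)] The integers
$$D(\omega,j)=\sum_{a\in\Omega}
\big|(\one_{\Lambda_a}*\one_{B_\omega})(j)-\one_{\{a\}}(w_j(\omega))\big|$$
satisfy
$$\frac1{N|\Omega'|}\sum_{\omega\in\Omega'}\sum_{j\in[N]}D(\omega,j)^p<\vp.$$
\item[ii)] The operator $M(z)=\sum_{j\in[N]}z^jV_{w_j}$ is conformal
whenever $|z|=1$.
\end{itemize}
\end{thm}

The proof uses the following colouring lemma.

\begin{lem}\label{L:1}
Let $1\le t<q$, let $\F$ be a set with $q$ elements, and let $\cA$ be the
family of its $t$-element subsets. Let $\cC$ be a nonempty set with at most
$k$ elements. Then there are a map $\chi:\cA\to\cC$ and a set
$\cG\subset\{(A,r)\in\cA\times\F:r\notin A\}$ such that
\begin{itemize}
\item[a)] for each $R\subset\F$ with $|R|=t+1$, the number of pairs
$(A,r)\in\cG$ with $A\cup\{r\}=R$ and $\chi(A)=c$ is the same for all
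$c\in\cC$,
\item[b)] the proportion of pairs in $\cA\times\F$ which are not in $\cG$
is at most $t/q+k/\sqrt t$.
\end{itemize}
\end{lem}

\begin{proof}
Choose the values $\chi(A)$ independently and uniformly in $\cC$. Fix $R$
with $|R|=t+1$. There are $t+1$ pairs $(A,r)$ with $A\cup\{r\}=R$, and their
first entries are distinct. Hence the number $n_c$ of these pairs with
$\chi(A)=c$ is binomially distributed, with mean $\bar n=(t+1)/|\cC|$ and
variance at most $\bar n$. We place $\min_cn_c$ pairs of each colour in
$\cG$ and discard the others. Doing so for every $R$ gives a). The number
of pairs discarded for a given $R$ is
$$|\cC|\big(\bar n-\min_c n_c\big)
\le k\Big(\sum_{c\in\cC}(n_c-\bar n)^2\Big)^{1/2},$$
and its expectation is at most $k\sqrt{t+1}$. Thus for some $\chi$ we
discard at most a proportion $k/\sqrt{t+1}$ of the pairs with $r\notin A$.
The pairs with $r\in A$ form a proportion $t/q$ of $\cA\times\F$, and b)
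follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:1}]
We identify $\Omega$ with the field $K$ of $k$ elements. Choose first
$t\in\N$, and then a power $q>\max(t,k)$ of $2$, so that
\begin{equation}\label{E:par}
\frac k{\sqrt t}<\frac\vp{16}\qquad\text{and}\qquad
\frac tq\le t\,q^{p-2}<\frac\vp{16}.
\end{equation}
The second choice is possible because $p<2$. Let $\F$ be the field of $q$
elements and let $\tau:\F\to K$ be an additive surjection. Let $\cA$,
$\chi$ and $\cG$ be given by Lemma~\ref{L:1} with $\cC=K\setminus\{0\}$.

Let $\Gamma$ be the space of $\F$-linear functionals on the space of
polynomials in $\F[x]$ of degree at most $t+1$. For $r\in\F$ let
$e_r\in\Gamma$ be evaluation at $r$. For $R\subset\F$ and $A\in\cA$ we put
$$P_R(x)=\prod_{s\in R}(x-s)\qquad\text{and}\qquad
\Gamma_A=\{\phi\in\Gamma:\phi(P_A)=0\}.$$
Note that $\Gamma_A$ is a hyperplane, and that $e_r\in\Gamma_A$ if and only
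if $r\in A$.

We next imitate the addition of $\Gamma$ inside $\Z$. Identify the additive
group $\Gamma$ with $(\Z/2\Z)^d$, choose an integer $m\ge3$ with
$2d/m<\vp/16$, and put $\ell=m^d$. Each $u\in[\ell]$ has $d$ digits in base
$m$, and we let $\bar u\in\Gamma$ be the vector of their parities. For
$\phi\in\Gamma$ let $\nu(\phi)\in[\ell]$ be the number whose digits are the
coordinates of $\phi$, read as $0$ or $1$. Call an integer {\em low} if it
belongs to $[\ell]$ and all its digits are at most $m-2$, and {\em inner} if
in addition all its digits are at least $1$. No carries occur when
$\nu(\phi)$ is added to a low number, so
\begin{equation}\label{E:carry}
v+\nu(\phi)\in[\ell]\quad\text{and}\quad
\overline{v+\nu(\phi)}=\bar v+\phi
\qquad\text{if $v$ is low and }\phi\in\Gamma.
\end{equation}
If $u$ is inner then $u-\nu(\phi)$ is low for every $\phi$. The proportion
of $u\in[\ell]$ which are not inner is at most $2d/m$.

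Let $N=|\cA|\ell$ and fix a bijection $\iota:\cA\to[\,|\cA|\,]$. Every
element of $[N]$ is uniquely of the form
$$j(A,u)=\iota(A)\ell+u,\qquad A\in\cA,\ u\in[\ell].$$
Let $\Omega'=\F\times\Gamma\times K^{\cA}$. Its cardinality is a power of
$2$ larger than $k$. For $\omega=(r,\gamma,y)\in\Omega'$ and $a\in K$ we
define
\begin{align*}
w_{j(A,u)}(\omega)&=
\begin{cases}
\chi(A)\,\tau\big((\gamma+\bar u)(P_{A\cup\{r\}})\big)
  &\text{if }(A,r)\in\cG,\\
y_A&\text{otherwise,}
\end{cases}\\
B_\omega&=\{v:\ v\text{ is low and }\gamma+\bar v\in\F e_r\},\\
\Lambda_a&=\big\{j(A,\nu(\phi)):\ A\in\cA,\ \phi\in\Gamma_A,\
\chi(A)\,\tau(\phi(xP_A))=a\big\}.
\end{align*}
The sets $\Lambda_a$ are pairwise disjoint, and
$\Lambda_a+B_\omega\subset[N]$ by \eqref{E:carry}. If $\gamma$ is uniformly
distributed on $\Gamma$ and $P\ne0$, then $\gamma(P)$ is uniformly
distributed on $\F$. It follows that each $w_j$ is uniformly distributed on
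$K$, even when $r$ is held fixed. In particular $w_j$ is balanced.

\medskip
\noindent{\em Proof of} i). Fix $\omega=(r,\gamma,y)$ and $j=j(A,u)$. By
\eqref{E:carry}, $(\one_{\Lambda_a}*\one_{B_\omega})(j)$ is the number of
points
\begin{equation}\label{E:line}
\phi\in\Gamma_A\cap(\gamma+\bar u+\F e_r)
\end{equation}
for which $u-\nu(\phi)$ is low and $\chi(A)\,\tau(\phi(xP_A))=a$.

Consider first the off-diagonal case $r\notin A$. Then
$e_r\notin\Gamma_A$, so exactly one $\phi$ satisfies \eqref{E:line}. Hence
$D(\omega,j)\le2$. Since $\phi(P_A)=0$ and $e_r(P_{A\cup\{r\}})=0$, this
$\phi$ satisfies
$$\phi(xP_A)=\phi\big((x-r)P_A\big)=(\gamma+\bar u)(P_{A\cup\{r\}}).$$
Comparing with the definition of $w_j$, we see that $D(\omega,j)=0$ if
$(A,r)\in\cG$ and $u$ is inner.

Consider now the diagonal case $r\in A$, in which $e_r\in\Gamma_A$. If
$\gamma+\bar u\notin\Gamma_A$, then no $\phi$ satisfies \eqref{E:line} and
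$D(\omega,j)=1$. If $\gamma+\bar u\in\Gamma_A$, then $q$ points satisfy
\eqref{E:line} and $D(\omega,j)\le q+1\le 2q$. The conditions $r\in A$ and
$\gamma+\bar u\in\Gamma_A$ hold together for a proportion $t/q^2$ of all
pairs $(\omega,j)$.

Combining the two cases with Lemma~\ref{L:1}~b) and \eqref{E:par}, we
obtain
$$\frac1{N|\Omega'|}\sum_{\omega,j}D(\omega,j)^p
\le2^p\Big(\frac tq+\frac k{\sqrt t}+\frac{2d}m\Big)
+(2q)^p\,\frac t{q^2}<4\cdot\frac{3\vp}{16}+4\cdot\frac{\vp}{16}=\vp.$$

\medskip
\noindent{\em Proof of} ii). Write $V_{A,u}$ for $V_{w_{j(A,u)}}$, and fix
$u,u'\in[\ell]$.

Let $A\ne A'$ and fix $r$. Then $w_{j(A,u)}$ and $w_{j(A',u')}$ are
independent as functions of $(\gamma,y)$. This is clear if one of the pairs
$(A,r)$, $(A',r)$ is not in $\cG$. If both are in $\cG$, then
$P_{A\cup\{r\}}$ and $P_{A'\cup\{r\}}$ are distinct monic polynomials of the
same degree. They are therefore linearly independent, and the values of
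$\gamma$ on them are independent. As both letters are uniformly distributed
for fixed $r$, averaging over $r$ gives
\begin{equation}\label{E:orth}
V_{A',u'}^*V_{A,u}=0\qquad\text{for }A\ne A'.
\end{equation}

\medskip
\noindent{\bf Claim.} The operator $\sum_{A\in\cA}V_{A,u'}^*V_{A,u}$ is a
scalar multiple of the identity.

\medskip
Let $g,g'\in L_2^0(K)$. We have
$$\sum_{A\in\cA}\langle V_{A,u}g,V_{A,u'}g'\rangle
=\frac1q\sum_{(A,r)\in\cA\times\F}\beta(A,r),$$
where $\beta(A,r)$ is the average of
$g(w_{j(A,u)})\,\overline{g'(w_{j(A,u')})}$ over $(\gamma,y)$, with $r$
fixed. If $(A,r)\notin\cG$ then $\beta(A,r)=\langle g,g'\rangle$. We group
the pairs in $\cG$ according to the set $R=A\cup\{r\}$. For such a pair,
$$\beta(A,r)=\frac1k\sum_{a\in K}g(a)\,\overline{g'(a+\chi(A)b_R)},
\qquad\text{where }\
b_R=\tau\big((\overline{u'}-\bar u)(P_R)\big).$$
If $b_R=0$, then again $\beta(A,r)=\langle g,g'\rangle$. If $b_R\ne0$, then,
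since $g'$ has mean zero,
$$\sum_{c\in K\setminus\{0\}}g'(a+c\,b_R)=-g'(a)\qquad\text{for all }a\in K.$$
By Lemma~\ref{L:1}~a), $\chi(A)$ takes every value in $K\setminus\{0\}$ the
same number of times, say $n_R$, on the group belonging to $R$. So the sum
of $\beta(A,r)$ over this group is $-n_R\langle g,g'\rangle$. In every case
we obtain $\langle g,g'\rangle$ times a number which does not depend on $g$
and $g'$. This proves the claim.

For $|z|=1$ it follows from \eqref{E:orth} that
$$M(z)^*M(z)=\sum_{u,u'\in[\ell]}z^{u-u'}\sum_{A\in\cA}V_{A,u'}^*V_{A,u},$$
and so $M(z)$ is conformal by the claim.
\end{proof}

\section{Approximately transitive transformations of infinite
multiplicity}\label{S3}

We will apply Theorem~\ref{T:1} repeatedly, using the words of one step as
the letters of the next. We first recall how such data define a
transformation by cutting and stacking, and show how conformality leads to
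spectral multiplicity.

Suppose that for each $n\in\N$ we are given a finite set $\Omega_n$, a
height $h_n\in\N$, a finite set $C_n\subset\Z$ with $|C_n|\ge2$, and
balanced maps $\pi_{n,c}:\Omega_{n+1}\to\Omega_n$ for $c\in C_n$. Assume
that the sets $c+[h_n]$, $c\in C_n$, are pairwise disjoint subsets of
$[h_{n+1}]$, and that
\begin{equation}\label{E:finite}
\prod_{n=1}^\infty\frac{h_{n+1}}{|C_n|h_n}<\infty.
\end{equation}
At stage $n$ there is one column for each $a\in\Omega_n$. It consists of
$h_n$ intervals, called {\em levels}, and $T$ translates each level other
than the top one onto the next. All levels of stage $n$ are disjoint and
have the same length. To pass to stage $n+1$, cut the column $a$ into
subcolumns of equal width, one for each pair
$(c,\omega)\in C_n\times\Omega_{n+1}$ with $\pi_{n,c}(\omega)=a$. As the
maps are balanced, the number of subcolumns does not depend on $a$. Put the
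subcolumn $(c,\omega)$ at the heights $c+[h_n]$ of the new column $\omega$,
and fill the remaining heights with new intervals.

This step multiplies the total length by $h_{n+1}/(|C_n|h_n)$. By
\eqref{E:finite} we may normalize so that the levels exhaust $X=[0,1)$,
with Lebesgue measure $\mu$. The top levels of stage $n$ have total measure
at most $1/h_n$, as do the bottom levels, and $h_n\to\infty$. Hence $T$ is
defined almost everywhere, and is invertible and measure preserving. If
$E_n(a)$ denotes the bottom level of the column $a$ of stage $n$, then we
have the disjoint union
\begin{equation}\label{E:stack}
E_n(a)=\bigcup\big\{T^cE_{n+1}(\omega):\ c\in C_n,\ \omega\in\Omega_{n+1},\
\pi_{n,c}(\omega)=a\big\}.
\end{equation}
The levels of stage $n$ are intervals whose lengths tend to zero and whose
total length tends to one. So for every measurable set $E$ there are unions
$E^{(n)}$ of levels of stage $n$ with $\mu(E\triangle E^{(n)})\to0$.

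\begin{lem}\label{L:2}
Assume that the operators
$$M_n(z)=|C_n|^{-1/2}\sum_{c\in C_n}z^cV_{\pi_{n,c}}$$
are conformal for all $n\in\N$ and $|z|=1$. Then for each $n$ there are
unit vectors $f_i\in L_2(\mu)$, $1\le i\le|\Omega_n|-1$, such that
\begin{equation}\label{E:corr}
\langle U^sf_i,f_{i'}\rangle=\delta_{ii'}\,\langle U^sf_1,f_1\rangle
\qquad\text{for all $i,i'$ and all }s\in\Z.
\end{equation}
Consequently, the spectral multiplicity of $T$ is at least $|\Omega_n|-1$.
\end{lem}

\begin{proof}
Let $E_n=\bigcup_{a\in\Omega_n}E_n(a)$, and define an isometry
$J_n:L_2^0(\Omega_n)\to L_2(\mu)$ by
$$J_ng=\mu(E_n)^{-1/2}\sum_{a\in\Omega_n}g(a)\one_{E_n(a)}.$$
By \eqref{E:stack} we have $\mu(E_n)=|C_n|\,\mu(E_{n+1})$ and
$$J_n=|C_n|^{-1/2}\sum_{c\in C_n}U^cJ_{n+1}V_{\pi_{n,c}}.$$
Let $m>n$. Iterating this identity gives
\begin{equation}\label{E:iter}
J_n=\sum_{j\in[h_m]}U^jJ_mQ_j,\qquad\text{where }\
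Q(z)=\sum_jz^jQ_j=M_{m-1}(z)\cdots M_n(z).
\end{equation}
Here $Q_j=0$ for $j\notin[h_m]$. The operator $Q(z)$ is conformal for
$|z|=1$. Therefore each $\sum_jQ_{j+s}^*Q_j$, being a Fourier coefficient
of $Q(z)^*Q(z)$, equals $\kappa_{m,s}$ times the identity for some number
$\kappa_{m,s}$.

Fix $s\ge0$ and $g,g'\in L_2^0(\Omega_n)$. Write $J_ng=f'+f''$, where $f''$
is the sum of those terms in \eqref{E:iter} for which $j\ge h_m-s$. The
isometries $U^jJ_m$, $j\in[h_m]$, have disjointly supported ranges. Hence
$$\langle U^sf',J_ng'\rangle=\sum_j\langle Q_jg,Q_{j+s}g'\rangle
=\kappa_{m,s}\langle g,g'\rangle.$$
The function $f''$ is the restriction of $J_ng$ to a set of measure at most
$s/h_m$, so $\|f''\|_2\to0$ as $m\to\infty$. Thus $J_n^*U^sJ_n$ is a limit
of scalar multiples of the identity, and so it is one itself. Taking
adjoints gives the same conclusion for $s<0$. The images under $J_n$ of an
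orthonormal basis of $L_2^0(\Omega_n)$ therefore satisfy \eqref{E:corr}.

By \eqref{E:corr}, the vectors $f_i$ generate mutually orthogonal cyclic
subspaces and have the same spectral measure. The last assertion now
follows from the spectral theorem.
\end{proof}

\begin{thm}\label{T:2}
There exist a weakly mixing, invertible, measure preserving transformation
$T$ of $[0,1)$ and measurable sets $(Y_n)_{n=1}^\infty$ with the following
properties.
\begin{itemize}
\item[i)] For every measurable set $E$ there are finite sets
$F_n\subset\Z$ such that
$$\lim_{n\to\infty}\Big\|\one_E-\sum_{s\in F_n}U^s\one_{Y_n}\Big\|_p=0
\qquad\text{for all }1\le p<2.$$
\item[ii)] $T$ is {\rm AT}$(p)$ for all $1\le p<2$. In particular, $T$ is
approximately transitive.
\item[iii)] $T$ has infinite spectral multiplicity.
\end{itemize}
\end{thm}

\begin{proof}
Let $\Omega_1$ have two elements and let $h_1=1$. Given $\Omega_n$ and
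$h_n$, apply Theorem~\ref{T:1} to $\Omega_n$ with exponent $p_n=2-1/n$ and
$\vp=1/n$. Let $\Omega_{n+1}=\Omega'$. We suppress the dependence on $n$ of
the other objects $N$, $w_j$, $B_\omega$, $\Lambda_a$, $D$ and $M$ provided
by that theorem. Put
\begin{gather*}
H_n=Nh_n,\qquad h_{n+1}=3H_n+1,\qquad S_n=\{0,\,H_n,\,2H_n+1\},\\
C_n=\{\sigma+jh_n:\ \sigma\in S_n,\ j\in[N]\},\qquad
\pi_{n,\sigma+jh_n}=w_j.
\end{gather*}
Thus the column $\omega$ consists of three copies of its word, with one new
level between the second copy and the third. We have
$h_{n+1}/(|C_n|h_n)=1+1/(3H_n)$ and $H_n\ge3^{n-1}$, so \eqref{E:finite}
holds. Let $T$ be the resulting transformation.

For $|z|=1$ the operator
$$M_n(z)=|C_n|^{-1/2}\big(1+z^{H_n}+z^{2H_n+1}\big)M(z^{h_n})$$
is conformal by Theorem~\ref{T:1}~ii). As $|\Omega_n|\to\infty$,
Lemma~\ref{L:2} gives iii).

To prove i), let
$$Y_n=\bigcup\big\{T^{\sigma+vh_n}E_{n+1}(\omega):\
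\omega\in\Omega_{n+1},\ \sigma\in S_n,\ v\in B_\omega\big\}.$$
Given a measurable set $E$, choose sets $I_n\subset[h_n]\times\Omega_n$ so
that the unions $E^{(n)}=\bigcup_{(i,a)\in I_n}T^iE_n(a)$ satisfy
$\mu(E\triangle E^{(n)})\to0$. Put
$$F_n=\{i+\lambda h_n:\ (i,a)\in I_n,\ \lambda\in\Lambda_a\}
\qquad\text{and}\qquad\Phi_n=\sum_{s\in F_n}U^s\one_{Y_n}.$$
Since the sets $\Lambda_a$ are disjoint, no element of $F_n$ is listed
twice. Since $\Lambda_a+B_\omega\subset[N]$, both $\Phi_n$ and
$\one_{E^{(n)}}$ vanish outside the levels
\begin{equation}\label{E:levels}
T^{\sigma+jh_n+i}E_{n+1}(\omega),\qquad
\sigma\in S_n,\ j\in[N],\ i\in[h_n],\ \omega\in\Omega_{n+1}.
\end{equation}
On the level \eqref{E:levels} their values are, using \eqref{E:stack},
$$\Phi_n=\sum_{a:\,(i,a)\in I_n}(\one_{\Lambda_a}*\one_{B_\omega})(j)
\qquad\text{and}\qquad
\one_{E^{(n)}}=\sum_{a:\,(i,a)\in I_n}\one_{\{a\}}(w_j(\omega)).$$
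Hence $|\Phi_n-\one_{E^{(n)}}|\le D(\omega,j)$ on this level. The levels
\eqref{E:levels} are disjoint and have equal measure, and $D$ takes
nonnegative integer values. So for $1\le p\le p_n$, Theorem~\ref{T:1}~i)
yields
$$\|\Phi_n-\one_{E^{(n)}}\|_p^p
\le\frac1{N|\Omega_{n+1}|}\sum_{\omega,j}D(\omega,j)^{p_n}<\frac1n.$$
As $p_n\to2$, this proves i).

Every nonnegative function in $L_p(\mu)$ is a limit of linear combinations
of indicator functions with nonnegative coefficients. The sets $Y_n$ do not
depend on $E$, so ii) follows from i) by taking $f=\one_{Y_n}$ with $n$
large.

It remains to show that $T$ is weakly mixing. If $E$ is invariant and
$\mu(E)>0$, then by i),
$$\frac{\mu(Y_n\cap E)}{\mu(Y_n)}
=\frac{\int_E\Phi_n\,d\mu}{\int_X\Phi_n\,d\mu}\longrightarrow1.$$
This cannot hold both for $E$ and for its complement, so $T$ is ergodic.
Now let $g\in L_2(\mu)$ be nonzero with $g\circ T=\zeta g$. Then
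$|\zeta|=1$, and by ergodicity we may assume that $|g|=1$. Choose linear
combinations $g_n$ of the indicator functions of the levels of stage $n$
with $\|g-g_n\|_2\to0$. Let $W_n$ be the union of the levels of stage $n+1$
whose heights lie in $[H_n]$, and let $W_n'=T^{H_n}W_n$. Then
$\mu(W_n)=\mu(W_n')\to1/3$. The three words in each column are identical,
so $g_n\circ T^{H_n}=g_n$ on $W_n$ and $g_n\circ T^{H_n+1}=g_n$ on $W_n'$.
It follows that
$$\max\big(|\zeta^{H_n}-1|,\,|\zeta^{H_n+1}-1|\big)\,\mu(W_n)^{1/2}
\le2\|g-g_n\|_2\longrightarrow0.$$
Thus $\zeta=1$ and $g$ is constant, as required.
\end{proof}

Theorem~\ref{T:2} shows that the exponent in the theorem of Hawkins and
Robinson is the best possible, and it separates AT from funny rank one.

\begin{cor}\label{C:1}
Let $1\le p<\infty$. Every probability preserving {\rm AT}$(p)$
transformation has simple spectrum if and only if $p\ge2$.
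\end{cor}

\begin{proof}
If $p\ge2$, then AT$(p)$ implies AT$(2)$, because
$\|\cdot\|_2\le\|\cdot\|_p$ and the bounded nonnegative functions are dense
in the positive cone of $L_2(\mu)$. By \cite{HR}, AT$(2)$ implies simple
spectrum. For $p<2$ we apply Theorem~\ref{T:2}.
\end{proof}

\begin{cor}\label{C:2}
There is a weakly mixing, probability preserving, approximately transitive
transformation which does not have funny rank one.
\end{cor}

\begin{proof}
A transformation of funny rank one is AT$(2)$, and so it has simple
spectrum. The transformation of Theorem~\ref{T:2} does not.
\end{proof}

Approximate transitivity and spectral multiplicity are defined for a
probability preserving flow in the same way, with real translations in
place of integer ones. By \cite{K}, every properly ergodic flow is the flow
of weights of a Krieger factor of type $\mathrm{III}_0$. By \cite{CW}, this
factor is ITPFI if and only if the flow is approximately transitive.

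\begin{cor}\label{C:3}
There is an {\rm ITPFI} factor of type $\mathrm{III}_0$ whose flow of
weights preserves a probability measure and has infinite spectral
multiplicity.
\end{cor}

\begin{proof}
Let $T$ be given by Theorem~\ref{T:2}, and consider its suspension flow on
$X\times[0,1)$, with Koopman operators $(U_t)_{t\in\mathbb R}$. This flow is
properly ergodic and preserves the product measure. For $s\in\Z$, $m\in\N$
and $j\in[m]$ we have
$$U_{s+j/m}\big(f\otimes\one_{[0,1/m)}\big)
=U^sf\otimes\one_{[j/m,(j+1)/m)}.$$
Finitely many nonnegative integrable functions on $X\times[0,1)$ can be
approximated, with a common $m$, by sums
$\sum_{j\in[m]}g_j\otimes\one_{[j/m,(j+1)/m)}$ in which $g_j\ge0$. Applying
the approximate transitivity of $T$ to all the functions $g_j$ which occur,
we see that the flow is approximately transitive.

For $s\in\Z$ and $0\le\theta<1$ we have
$$\langle U_{s+\theta}(f\otimes\one),f'\otimes\one\rangle
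=(1-\theta)\langle U^sf,f'\rangle+\theta\langle U^{s+1}f,f'\rangle.$$
So if the vectors $f_i$ satisfy \eqref{E:corr}, then the vectors
$f_i\otimes\one$ generate mutually orthogonal cyclic subspaces for the flow
and have the same spectral measure. By Lemma~\ref{L:2} the flow has
infinite spectral multiplicity.
\end{proof}

\section{Open problems}\label{S4}

Our construction does not decide the following questions.

\begin{probs}
Let $T$ be an approximately transitive, probability preserving
transformation.
\begin{itemize}
\item[i)] Can the spectral multiplicity of $T$ be finite and larger than
one?
\item[ii)] Can $T$ be mixing and fail to have simple spectrum? Can it have
countable Lebesgue spectrum?
\item[iii)] Must $T$ be AT$(p)$ for some $p>1$?
\item[iv)] If $T$ is AT$(2)$, must it have funny rank one?
\end{itemize}
\end{probs}

\end{document}
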